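\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\per}{per}

\title{Counting periodic flat tori by volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

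\begin{abstract}
Let $\Gamma$ be $\SL_3(\Z)$, or the cocompact lattice of $\SL_3(\R)$ given by a maximal order in a division algebra of degree three over $\Q$. We prove that the number of periodic flat tori of volume at most $V$ in the space of Weyl chambers is asymptotic to $C_\Gamma\, e^{3\sqrt V}/V$. Each torus is counted once, with no weight. The same law holds for the sum of the class numbers of totally real cubic orders of regulator at most $V$. The count is carried by explicit one-parameter families of orders, and all but a proportion $e^{-c\sqrt V}$ of the tori are almost hexagonal.
\end{abstract}

\section{Introduction}

Let $G=\SL_3(\R)$. Let $A$ be the subgroup of positive diagonal matrices and $M$ the subgroup of diagonal matrices with entries $\pm1$. We identify $\fa=\mathrm{Lie}\,A$ with the plane $Y_1+Y_2+Y_3=0$ and give it the measure $dY_1\,dY_2$. The measure induced by the Killing form is $6\sqrt3$ times larger.

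Let $\cR$ be a maximal order in a central simple algebra $\cB$ of degree three over $\Q$. Then $\cB\otimes\R\simeq M_3(\R)$, and the elements of $\cR$ of reduced norm one form a lattice $\Gamma<G$. It is $\SL_3(\Z)$ for the matrix algebra, and it is cocompact for a division algebra. We count the compact $A$-orbits in the space of Weyl chambers $\Gamma\backslash G/M$, in order of volume.

\subsection{Earlier works in rank one}

\paragraph{Prime geodesic theorems}
Huber \cite{Hub} showed that a compact hyperbolic surface has asymptotically $e^T/T$ primitive closed geodesics of length at most $T$. Margulis \cite{Mar} obtained the corresponding law in variable negative curvature. In these theorems the periodic orbits are ordered by their own size and each is counted once.

\paragraph{Sums of class numbers}
On the modular surface, closed geodesics are ideal classes of real quadratic orders, and lengths are multiples of regulators. In this way Sarnak \cite{Sar} found the asymptotic behavior of the sum of the class numbers of real quadratic orders, ordered by regulator. Deitmar \cite{Dei02} and Deitmar--Hoffmann \cite{DH} treated complex cubic orders. In all these cases the unit group has rank one.

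\subsection{Main results}

\begin{defin}
The set of \emph{periods} of an $A$-orbit $F\subset\Gamma\backslash G/M$ is
\[\Lambda(F):=\{Y\in\fa \mid ze^Y=z \text{ for all } z\in F\}.\]
We call $F$ a \emph{periodic flat torus} if $\Lambda(F)$ is a lattice of $\fa$. Its volume $\vol_\fa(F)$ is the covolume of $\Lambda(F)$. We denote by $N_\Gamma(V)$ the number of periodic flat tori of volume at most $V$.
\end{defin}

\paragraph{Main counting results}

\begin{theorem}\label{thm-tori}
There exists $C_\Gamma>0$ such that, as $V\to\infty$,
\[N_\Gamma(V)=\frac{e^{3\sqrt V}}{V}\Big(C_\Gamma+O(V^{-1/2})\Big).\]
\end{theorem}

The arithmetic counterpart is an analogue of Sarnak's theorem in unit rank two. For an order $\cO$, denote by $R(\cO)$ its regulator and by $h(\cO)$ the order of its Picard group.

\begin{theorem}\label{thm-class}
There exists $C>0$ such that, summing over isomorphism classes of orders in totally real cubic fields,
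\[\sum_{R(\cO)\le V}\frac{h(\cO)}{|\mathrm{Aut}\,\cO|}=\frac{e^{3\sqrt V}}{V}\Big(C+O(V^{-1/2})\Big).\]
\end{theorem}

Both are deduced from Theorem \ref{thm-precise}, which has an error term $O(e^{(3-c)\sqrt V})$.

\paragraph{Distribution of the tori}
The \emph{shape} of $F$ is the unimodular lattice $\Lambda(F)/\sqrt{\vol_\fa(F)}$. Denote by $\Lambda_0:=\Z^3\cap\fa$ the hexagonal lattice.

\begin{theorem}\label{thm-shape}
For every neighbourhood $\mathcal U$ of $\Lambda_0$ there exists $c>0$ such that only $O_{\mathcal U}(e^{(3-c)\sqrt V})$ periodic flat tori of volume at most $V$ have their shape outside $\mathcal U$.
\end{theorem}

Let $\mathcal P_F$ be the invariant probability measure on $F$ and $m_\Gamma$ the Haar probability measure. Combining Theorem \ref{thm-tori} with Duke's theorem for cubic fields \cite{ELMV11} gives a formula of Bowen--Margulis type.

\begin{corol}\label{cor-equi}
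For $\Gamma=\SL_3(\Z)$ and every bounded continuous function $f$ on $\Gamma\backslash G/M$,
\[Ve^{-3\sqrt V}\sum_{\vol_\fa(F)\le V}\int f\,d\mathcal P_F\ \xrightarrow[V\to\infty]{}\ C_\Gamma\int f\,dm_\Gamma .\]
\end{corol}

\begin{rem}
To our knowledge, no asymptotic formula was known for the number of periodic tori of an irreducible lattice of higher rank.

1. The higher rank prime geodesic theorems of Deitmar \cite{Dei04}, Deitmar--Gon--Spilioti \cite{DGS}, Guedes Bonthonneau--Guillarmou--Weich \cite{GGW} and Dang--Li \cite{DL} count pairs consisting of a torus and one of its periods. They order the pairs by the period and weight them by the volume of the torus. That volume is not controlled by a single period, and these theorems do not determine $N_\Gamma(V)$.

2. Oh \cite{Oh} proved that the number of tori of bounded volume is finite, for general lattices. Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV09,ELMV11} related volumes to discriminants, and proved that the tori of given volume equidistribute for $\SL_3(\Z)$. Cusick's lower bound for the regulator \cite{Cus}, together with a count of characteristic polynomials, gives $N_\Gamma(V)\le e^{(4+o(1))\sqrt V}$.

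3. The constant is explicit:
\begin{equation}\label{eq-constant}
C_\Gamma=\frac16\sum_{a}\frac{w(a)}{(a_1a_2a_3)^2}.
\end{equation}
Here $a$ runs, up to sign, over the triples of pairwise coprime nonzero integers such that $a_1a_2a_3$ divides $a_1^3+a_2^3+a_3^3$, and $w(a)$ is a bounded Euler product. The triple $(1,1,1)$ gives the simplest cubics of Shanks \cite{Sha}, and $(1,1,-1)$ gives the family of Thomas \cite{Tho} and Ennola \cite{Enn}. The triples $(b,1,-1)$ give orders of the type used by Cassels \cite{Cas}. David and Shapira \cite{DS} studied families of this kind in general and computed their limit shapes. What is new here is that all other orders are negligible.

4. Dang, Gargava and Li \cite{DGL} proved that the shapes of periodic tori are dense. By Theorem \ref{thm-shape}, when the tori are ordered by volume their shapes concentrate at one point.

5. The proof is specific to degree three. We do not know the growth constant for $\SL_n(\Z)$ with $n\ge4$. We also do not obtain an asymptotic formula for maximal orders alone, which would call for a squarefree sieve for quartic polynomials.
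\end{rem}

\subsection{On the proof of the main theorem}

An order of discriminant $D$ and regulator at most $V$ accounts for roughly $\sqrt D$ tori. The problem is therefore to find the orders whose discriminant is large compared with their regulator. Let $\eps,\eta$ be a reduced pair of fundamental units. We bound the number of orders in two ways.

If $D$ is small, then the characteristic polynomial of $\eps$ has a small discriminant or a discriminant with a large square factor. Such polynomials are rare. The main case uses a short vector in a congruence lattice, an idea that appears in Greaves' work on binary forms \cite{Gre}.

If $D$ is large, then the determinants formed from $1,\eps,\eta,\eps\eta$ are small multiples of $\sqrt D$. They satisfy divisibility relations, so that three integers essentially determine the order. This count fails only when three of the four units are linearly dependent.

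An inequality for plane lattices shows that a weighted average of the two bounds always saves a power. What remains are the orders with three linearly dependent units. They form one-parameter families, over which we average the class number.

\subsection*{Organization of the paper}
Section 2 translates the problem into a sum over orders and proves the inequality for plane lattices. Section 3 describes the families. Section 4 shows that the other orders are negligible. Section 5 contains the proofs of the main theorems. The mean value of the class number in a family is computed in the Appendix.

\paragraph{Notation.}
We write $f\ll g$ or $f=O(g)$ if $|f|\le Cg$ for a constant $C$ depending at most on $\Gamma$ and on the parameter $\kappa$ of Section 3. We write $f\asymp g$ if $f\ll g\ll f$. A factor $X^{o(1)}$ stands for a quantity that is $O_\theta(X^\theta)$ for every $\theta>0$. We use freely that a nonzero integer $n$ has $|n|^{o(1)}$ divisors, and that an invertible residue modulo $n$ has $|n|^{o(1)}$ square roots and cube roots.

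\section{Background}

\begin{center}
\fbox{\begin{minipage}{.78\textwidth}
From now on, an \emph{order} is a subring $\cO\subset\R^3$ that is a lattice and an integral domain, and a \emph{unit} is a unit of norm one. The parameter $V$ is large and $X:=e^{\sqrt V}$.
\end{minipage}}
\end{center}

An abstract totally real cubic order gives $6/|\mathrm{Aut}\,\cO|$ orders in this sense. We denote the discriminant by $D(\cO)$. The map $\eps\mapsto\log|\eps|$ identifies the units with a lattice $\Lambda(\cO)\subset\fa$ of covolume $R(\cO)$. We use the norm
\[|Y|:=\max_iY_i-\min_iY_i .\]
There are finitely many cubic integers with bounded conjugates. Hence $|\log|\eps||\gg1$ for $\eps\ne1$, and a given field has $O(1)$ units with $\log|\eps|$ in a given ball of radius $O(1)$.

\paragraph{Tori and orders}
Let $S$ be the set of primes at which $\cB$ ramifies. For $p\notin S$, set $\nu_p(\cO)=2$ if $\cO=\Z+p\cO'$ for an order $\cO'$, and $\nu_p(\cO)=1$ otherwise. For $p\in S$, let $\nu_p(\cO)$ be the residue degree of $\cO\otimes\Z_p$ if this ring is the maximal order of a field, and $0$ otherwise. Each $\nu_p(\cO)$ is at most $3$ and depends only on $\cO/p^2\cO$. Set $\nu:=\prod_p\nu_p$.

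\begin{lem}\label{lem-tori}
Each periodic flat torus $F$ has an associated order $\cO$, with $\Lambda(F)=\Lambda(\cO)$. The number of tori associated with $\cO$ is $\nu(\cO)h(\cO)$.
\end{lem}

\begin{proof}
Let $F=\Gamma gAM$. The diagonal matrices $d$ with $gdg^{-1}\in\cR$ form a discrete subring $\cO\subset\R^3$. The periods of $F$ are the logarithms of its elements of determinant one. By Dirichlet's unit theorem, $F$ is a torus exactly when $\cO$ is an order. By the Skolem--Noether theorem, the tori associated with $\cO$ correspond to the optimal embeddings $\cO\to\cR$ up to conjugation by $\Gamma$, or equivalently by $\cR^\times=\pm\Gamma$.

Let $K=\cO\otimes\Q$. If $K$ does not embed in $\cB$, then it is not a field at some $p\in S$ and $\nu(\cO)=0$. Otherwise fix an embedding and let $\mathcal E$ be the set of finite ideles $x\in\widehat\cB^\times$ with $K\cap x\widehat\cR x^{-1}=\cO$. Eichler's theorem \cite[\S34--35]{Rei} gives $\widehat\cB^\times=\cB^\times\widehat\cR^\times$, so we have to count $K^\times\backslash\mathcal E/\widehat\cR^\times$. This set maps onto $\widehat K^\times\backslash\mathcal E/\widehat\cR^\times$ with fibres $\mathrm{Pic}(\cO)$, and the target is a product of local sets.

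For $p\in S$, the local algebra has a unique maximal order. The local set is empty unless $\cO_p$ is maximal, and then it has $\nu_p(\cO)$ elements, as one sees by taking valuations.

For $p\notin S$, the local set consists of the isomorphism classes of lattices $I$ with multiplier ring $\cO_p$. These were determined by Faddeev \cite{Fad}, and we recall the argument. If $\nu_p(\cO)=1$, then $\cO_p$ is Gorenstein \cite[\S5]{GGS} and $I\simeq\cO_p$. Otherwise $\cO_p$ is local with maximal ideal $p\cO'_p$, and is not isomorphic to its dual. By Nakayama's lemma, $[\cO'I:I]$ is $p$ or $p^2$, and in the second case $I\simeq\cO_p$. The same applies to the dual lattice $I^\vee$. Suppose that both indices are $p$. Then the largest $\cO'$-submodule $I'$ of $I$ has index $p$, so the multiplication map $\cO'/\cO\to\mathrm{Hom}(I/I',\cO'I/I)$ goes from a plane to a line. Its kernel gives a multiplier of $I$ outside $\cO_p$, which is absurd. Hence $I\simeq\cO_p$ or $I\simeq\cO_p^\vee$.
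\end{proof}

In the rest of the paper, $\nu$ denotes either this weight or the constant weight $\nu_p=1$. In the second case we take $S=\emptyset$.

\paragraph{Class number formula}
Set
\[L(s,\cO):=\zeta(s)^{-1}\prod_{\mathfrak p}(1-|\cO/\mathfrak p|^{-s})^{-1}=\sum_{n\ge1}\chi_\cO(n)n^{-s},\]
where $\mathfrak p$ runs over the maximal ideals of $\cO$. The coefficient $\chi_\cO(n)$ depends only on $\cO/n\cO$, and is bounded in absolute value by the number of divisors of $n$. The class number formula and \cite[I.12.12]{Neu} give
\begin{equation}\label{eq-cnf}
h(\cO)R(\cO)=\tfrac14\sqrt{D(\cO)}\,L(1,\cO),\qquad \nu(\cO)L(1,\cO)\le D(\cO)^{o(1)}.
\end{equation}

\paragraph{Overorders}
An order containing $\cO_0$ with index $f$ is determined by a lattice containing the plane lattice $\cO_0/\Z$ with index $f$. There are $f^{1+o(1)}$ of these, and $f^2$ divides $D(\cO_0)$. Hence
\begin{equation}\label{eq-over}
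\sum_{\cO\supset\cO_0}\sqrt{D(\cO)}\le D(\cO_0)^{1/2+o(1)} .
\end{equation}
For monogenic orders we need more.

\begin{lem}\label{lem-over}
Let $\xi$ be a cubic integer with minimal polynomial $P$.
\begin{itemize}
\item[(i)] If $\cO$ contains $\Z[\xi]$ with index $f$, there are integers $m,f'\ge1$ and $\rho,\beta_0,\beta_1,\beta_2$ such that $f=m^3f'$ and
\[P(\rho+x)=x^3+m\beta_2x^2+m^2f'\beta_1x+m^3f'^2\beta_0 .\]
\item[(ii)] At most $3(k+1)p^{\lfloor k/3\rfloor}$ orders contain $\Z[\xi]$ with index $p^k$. Hence at most $f^{1/3+o(1)}$ orders contain it with index $f$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\xi=\rho+m\omega$, where $1,\omega,\theta$ is a basis of $\cO$. After translating $\omega$ and $\theta$ by integers we may assume $\omega\theta\in\Z$. The Delone--Faddeev multiplication table \cite[\S4]{GGS} then reads $\omega\theta=-ad$ and $\omega^2=-ac+b\omega-a\theta$, with $a,b,c,d\in\Z$. So $\omega$ is a root of $x^3-bx^2+acx-a^2d$, and $[\cO:\Z[\omega]]=|a|$. This proves (i) with $f'=|a|$.

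The ring $\cO=\Z+\Z\omega+\Z(\omega^2-b\omega)/a$ is determined by $m$, $f'$ and the class of $\rho$ modulo $mf'$. Let $m=p^i$ and $f'=p^j$. Since $p^{3i+2j}$ divides $P(\rho)$, the integer $\rho$ is within $p^{-i-2j/3}$ of one of the three roots of $P$ in $\overline{\Q}_p$. This leaves at most $3p^{\lfloor j/3\rfloor}$ classes modulo $p^{i+j}$, and (ii) follows.
\end{proof}

\subsection{Reduced bases of period lattices}

For $\lambda,\mu\in\fa$, set $\per(\lambda,\mu):=\max_{i\neq j}(\lambda_i+\mu_j)$. If $\eps,\eta$ are units with logarithms $\lambda,\mu$, then expanding the determinant gives
\begin{equation}\label{eq-per}
\det(1,\eps,\eta)\ll e^{\per(\lambda,\mu)},\qquad \det(1,\eps,\eps^2)\ll e^{|\lambda|}.
\end{equation}

\begin{lem}\label{lem-geom}
Every lattice of covolume $R$ in $\fa$ has a basis $\lambda,\mu$ with $|\lambda|\le|\mu|$ such that, for some $\psi\in[0,1/3]$,
\[|\lambda|\,|\mu|\le\frac{4R}{1+3\psi^2},\qquad \per(\lambda,\mu)\le\frac{1+3\psi}{2}\,|\mu| .\]
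\end{lem}

\begin{proof}
Take a basis with $|\lambda|\le|\mu|\le|\mu\pm\lambda|$, and set $e=\lambda/|\lambda|$ and $e'=\mu/|\mu|$. By convexity $|\mu+x\lambda|\ge|\mu|$ for $|x|\ge1$, hence $|e\pm e'|\ge1$.

The maximum and minimum of $e$ occupy two of the three coordinates, and so do those of $e'$. After changing signs and permuting coordinates, we may therefore assume that both vectors have their maximum in the third coordinate. Let $n,n'\in[-1/3,1/3]$ be their middle values. If these lie in the same coordinate, then $|e-e'|=\frac32|n-n'|$. So one of them is $-1/3$, and for that vector the middle value equals the minimum. Thus we may always write
\[e=\Big(-\frac{1+n}2,\ n,\ \frac{1-n}2\Big),\qquad e'=\Big(n',\ -\frac{1+n'}2,\ \frac{1-n'}2\Big).\]
Then $|e-e'|=1+\frac32(n+n')$, so $n+n'\ge0$. Set $\psi=\max(n,n')$, so that $|n|,|n'|\le\psi$. We obtain
\[\frac{R}{|\lambda||\mu|}=\frac{1+n+n'-3nn'}4\ge\frac{1+3\psi^2}{4}.\]
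Finally, if $i\ne j$ then one of the two indices differs from $3$. Hence $\lambda_i+\mu_j\le\big(\frac{1+\psi}2+\psi\big)|\mu|$.
\end{proof}

With \eqref{eq-per}, this recovers Cusick's inequality up to a constant: for the basis $\lambda,\mu$ of $\Lambda(\cO)$,
\begin{equation}\label{eq-cusick}
\sqrt{D(\cO)}\ll e^{|\lambda|}\le e^{2\sqrt{R(\cO)}} .
\end{equation}

\section{A configuration of three units}

\begin{defin}
Three distinct units $u_1,u_2,u_3$ of an order are \emph{aligned} if
\[a_1u_1+a_2u_2+a_3u_3=0\]
for a primitive vector $a\in\Z^3$. We consider such triples up to multiplication by a unit. We set $\Pi=\Pi(a):=|a_1a_2a_3|$.
\end{defin}

The $a_i$ are nonzero, because the ratios $u_i/u_j$ are irrational.

\paragraph{Binary cubic forms}
Let $E_a=\Z^3/\Z a$ and let $e_1,e_2,e_3\in E_a$ be the images of the standard basis. For a suitable orientation, $\det(e_1,e_2)=a_3$, and cyclically. The map $e_i\mapsto u_i$ pulls the norm back to an integral binary cubic form $\Phi$ on $E_a$ with
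\begin{equation}\label{eq-thue}
\Phi(e_1)=\Phi(e_2)=\Phi(e_3)=1 .
\end{equation}
We call a primitive vector $a$ with nonzero entries \emph{admissible} if \eqref{eq-thue} has an integral solution $\Phi$. The $e_i$ are then primitive, so the $a_i$ are pairwise coprime. The identity $\Phi(a_1e_1+a_2e_2)=-a_3^3$ and its permutations give
\begin{equation}\label{eq-hesse}
\Pi\ \text{ divides }\ a_1^3+a_2^3+a_3^3 .
\end{equation}
Conversely, these two conditions make the linear system \eqref{eq-thue} solvable in every $\Z_p$, hence in $\Z$. We fix one vector in each pair $\pm a$.

Let $\ell_i=\det(e_i,\cdot)$. By Gauss's lemma, the solutions of \eqref{eq-thue} are the forms
\[\Phi_t=\Phi_0+t\,\ell_1\ell_2\ell_3,\qquad t\in\Z .\]
Suppose that $\Phi=\Phi_t$ is irreducible. In a basis of $E_a$ starting with $e_j$, it reads $\Nm(x+y\xi)$ for a cubic integer $\xi$. The $e_i$ then define aligned units of $\Z[\xi]$ with $u_j=1$. Their ratios generate the ring $\Z[\xi]$, whose discriminant is that of $\Phi$. If $\{i,j,k\}=\{1,2,3\}$, then $u_i\in\Z\pm a_k\xi$, so
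\begin{equation}\label{eq-index}
\big[\Z[\xi]:\Z[u_i/u_j]\big]=|a_k|^3 .
\end{equation}

The values of $\Phi$ at $a_1e_1$, $a_2e_2$ and $a_1e_1+a_2e_2$ show that
\begin{equation}\label{eq-poly}
\Phi(-a_1e_1+a_2Ze_2)=a_2^3Z^3+(a_1^3+a_2^3+a_3^3)Z^2-a_1^3+T\,Z(Z+1)
\end{equation}
for an integer $T$. At this point the product $\ell_1\ell_2\ell_3$ takes the value $-\Pi^2Z(Z+1)$. So $T$ runs through a residue class $\mathcal T_a$ modulo $\Pi^2$ as $t$ runs through $\Z$. The roots of \eqref{eq-poly} are the conjugates of $z=a_1u_1/(a_2u_2)$, and its discriminant is $\Pi^6\,\mathrm{disc}\,\Phi$.

Denote by $\varpi_1,\varpi_2,\varpi_3$ the orthogonal projections to $\fa$ of the standard basis of $\R^3$. Set
\[\tau=\log|T|,\qquad \alpha_i=\log|a_i|,\qquad \alpha=\log\Pi,\qquad \delta(a)=\frac12\sum_{i<j}(\alpha_i-\alpha_j)^2\le\alpha^2 .\]

\begin{lem}\label{lem-family}
Let $T\in\mathcal T_a$ with $|T|/\Pi^4$ larger than an absolute constant. Then $\Phi$ is irreducible and has three real roots. For a unique ordering of the embeddings, the ring generated by the $u_i/u_j$ is an order $\cO_{a,T}$ in which
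\begin{equation}\label{eq-logs}
\log|u_i/u_j|=(\tau-3\alpha_j)\varpi_j-(\tau-3\alpha_i)\varpi_i+O(\Pi^3/|T|).
\end{equation}
The regulator $R_{a,T}$ of the group generated by these ratios and the discriminant satisfy
\begin{equation}\label{eq-RD}
R_{a,T}=(\tau-\alpha)^2-\delta(a)+O\Big(\frac{\tau\Pi^3}{|T|}\Big),\qquad
\sqrt{D(\cO_{a,T})}=\frac{T^2}{\Pi^3}\Big(1+O\Big(\frac{\Pi^3}{|T|}\Big)\Big).
\end{equation}
\end{lem}

\begin{proof}
The polynomial \eqref{eq-poly} has three real roots, given with relative error $O(\Pi^3/|T|)$ by
\[z\approx a_1^3/T,\qquad z\approx-T/a_2^3,\qquad z+1\approx a_3^3/T .\]
An integral linear factor of $\Phi$ takes the values $\pm1$ at the $e_i$. It would give a root with $|z|=|a_1/a_2|$ and $|z+1|=|a_3/a_2|$, and there is none. So $\Phi$ is irreducible.

Order the embeddings as displayed, and let $\{i,j,k\}=\{1,2,3\}$. At the $i$-th embedding, $|a_iu_i|/|a_ju_j|\approx|a_i|^3/|T|$ and $|a_ju_j|\approx|a_ku_k|$. This is \eqref{eq-logs}. Since $\det(\varpi_1,\varpi_2)=1/3$, and cyclically, the main term of the regulator is
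\[\frac13\sum_{i<j}(\tau-3\alpha_i)(\tau-3\alpha_j)=(\tau-\alpha)^2-\delta(a).\]
The discriminant of \eqref{eq-poly} is $T^4(1+O(\Pi^3/|T|))$, which gives the last formula.
\end{proof}

\paragraph{Special orders}
Fix a sufficiently small $\kappa>0$. Let $\cS(V)$ be the set of pairs $(a,T)$, with $a$ admissible and $T\in\mathcal T_a$, such that
\[\Pi\le X^\kappa,\qquad |T|\ge X^{1-\kappa},\qquad R_{a,T}\le V .\]
By \eqref{eq-RD}, these pairs satisfy $\tau\le\alpha+\sqrt{V+\alpha^2}+o(1)$. Hence
\begin{equation}\label{eq-range}
|T|\ll X\,\Pi^{1+\kappa},\qquad \tau-3\alpha_i=(1+O(\kappa))\sqrt V ,
\end{equation}
with absolute constants.

\begin{defin}
An order is \emph{special} if its group of units is generated by the ratios $u_i/u_j\in\cO_{a,T}$ for some $(a,T)\in\cS(V)$.
\end{defin}

\begin{lem}\label{lem-special}
For $V$ large enough, the following hold.
\begin{itemize}
\item[(i)] If $\cO$ is special, then $\Lambda(\cO)/\sqrt V$ is $O(\kappa)$-close to $\Lambda_0$, and the pair $(a,T)$ is unique.
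\item[(ii)] If $(a,T)\in\cS(V)$, every order containing $\cO_{a,T}$ with index at most $X^\kappa$ is special for this pair.
\item[(iii)] Let $R(\cO)\le V$ and $\sqrt{D(\cO)}\ge X^{2-\kappa}$. If the units of $\cO$ are generated by the ratios of an aligned triple with $\Pi\le X^\kappa$, then $\cO$ is special.
\end{itemize}
\end{lem}

\begin{proof}
(i) By \eqref{eq-logs} and \eqref{eq-range}, $\log|u_i/u_j|$ is within $O(\kappa\sqrt V)$ of $\sqrt V(\varpi_j-\varpi_i)$. This proves the first assertion. It also shows that $u_i/u_j$ is the only unit whose logarithm is within $\sqrt V/3$ of that point. The ratios determine $\pm a$ and $\Phi$.

(ii) Such an order has $\sqrt D\gg X^{2-6\kappa}$. If it had more units, its regulator would be at most $V/2$, and \eqref{eq-cusick} would give $\sqrt D\ll X^{\sqrt2}$.

(iii) The discriminant of \eqref{eq-poly} is $O((|T|+\Pi^3)^4)$ and is at least $D(\cO)$. So $|T|\gg X^{1-\kappa/2}$ and Lemma \ref{lem-family} applies. Renumbering the $u_i$ so that \eqref{eq-logs} holds gives a pair in $\cS(V)$.
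\end{proof}

\section{Orders with small regulator}

This section is devoted to the following estimate.

\begin{prop}\label{prop-main}
There exists $c=c(\kappa)>0$ such that
\[\sum_{\substack{R(\cO)\le V\\ \cO\text{ not special}}}\sqrt{D(\cO)}\ll X^{3-c}.\]
\end{prop}

The characteristic polynomial of a unit $\eps$ with $\log|\eps|=\lambda+O(1)$ is
\[P(x)=x^3-b_1x^2+b_2x-1,\qquad b_1\ll H_1:=e^{\max\lambda_i},\qquad b_2\ll H_2:=e^{-\min\lambda_i}.\]
Since $H_1H_2=e^{|\lambda|}$, there are $O(e^{|\lambda|})$ such units in all orders together. We improve on this trivial bound in two ways.

\subsection{Counting with one unit}

\begin{lem}\label{lem-one}
Let $\lambda\in\fa$, $H=e^{|\lambda|}$ and $Q\gg1$. The number of units $\eps$ with $\log|\eps|=\lambda+O(1)$ that lie in an order with $\sqrt D\asymp H/Q$ is at most
\[H^{o(1)}\big(HQ^{-1/5}+H^{2/3}Q^{1/2}\big).\]
\end{lem}

\begin{proof}
We may assume that $Q$ is large, and $Q\ll H$. Replacing $\eps$ by $\eps^{-1}$ if necessary, we may assume $H_1\le H_2$. We always have $H_2\le H_1^2$, so $H_2\le H^{2/3}$ and $H_1\ge H^{1/3}$. The roots of $P$ satisfy
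\[|\theta_1|\asymp H_1,\qquad |\theta_2|\asymp H_2/H_1,\qquad |\theta_3|\asymp1/H_2 .\]
Hence $\sqrt{\mathrm{disc}\,P}\asymp H/Q_\infty$, where $Q_\infty:=H_1/|\theta_1-\theta_2|\gg1$. In the notation of Lemma \ref{lem-over}, we get $Q\asymp Q_\infty m^3f'$. So one of the three cases below occurs.

\emph{Case 1: $Q_\infty\ge Q^{1/10}$.} Then $|\theta_1|\asymp|\theta_2|$, so $H_2\asymp H_1^2$ and
\[b_1^2-4b_2=(\theta_1-\theta_2)^2+O(1)\ll H_2Q^{-1/5}+1 .\]
This leaves $O(HQ^{-1/5}+H_1)$ polynomials.

\emph{Case 2: $m\ge Q^{1/10}$.} Lemma \ref{lem-over} gives $\rho^3\equiv1$ and $b_1\equiv3\rho$ modulo $m$, and $b_1^2\equiv3b_2$ modulo $m^2$. Moreover $m\ll H^{1/3}\le H_1$. The number of polynomials is at most
\[H^{o(1)}\sum_{Q^{1/10}\le m\ll H_1}\frac{H_1}{m}\Big(\frac{H_2}{m^2}+1\Big)\le H^{o(1)}\big(HQ^{-1/5}+H_1\big).\]

\emph{Case 3: $f'\in[U,2U]$ with $Q^{3/5}\ll U\ll Q$.} We have $f'^2\mid P(\rho)$ and $f'\mid P'(\rho)$. By Minkowski's theorem, the congruence $x\equiv\rho y \pmod{f'}$ has a nonzero solution with $|x|,|y|\le\sqrt{f'}$. Divide it by the greatest common divisor $g$ of its entries, and set $f_1=f'/\gcd(g,f')$. We obtain coprime integers $x,y$ with
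\[x\equiv\rho y \pmod{f_1},\qquad \max(|x|,|y|)\le\min\big(\sqrt{f'},\ f_1/\sqrt{f'}\big).\]
In particular $f_1\in[U_1,2U_1]$ for one of $H^{o(1)}$ values $U_1\in[\sqrt U,2U]$. Taylor's formula at $\rho$ gives
\begin{align}
x^3-b_1x^2y+b_2xy^2-y^3&=f_1^2k,\qquad k\in\Z\setminus\{0\},\label{eq-A}\\
3x^2-2b_1xy+b_2y^2&\equiv0\pmod{f_1}.\label{eq-B}
\end{align}
The left side of \eqref{eq-A} is coprime to $xy$. So $f_1k$ is coprime to $xy$, and $xy\ne0$ because $f_1>1$. Moreover,
\[|k|\ll H_2\max(|x|,|y|)^3/f_1^2\le H_2U^{-1/2}.\]

Fix $x,y,k$. The congruence $f_1^2k\equiv x^3-y^3\pmod{xy}$ leaves $H^{o(1)}(1+U_1/|xy|)$ values of $f_1$. Fix also $f_1$. Then \eqref{eq-A} determines $(b_1,b_2)$ up to adding $j(y,x)$ with $j\in\Z$. This changes the left side of \eqref{eq-B} by $-jxy^2$, so $j$ is determined modulo $f_1$. There remain $O(1+H_1/(|y|U_1))$ polynomials. The total is at most
\[H^{o(1)}\frac{H_2}{\sqrt U}\sum_{1\le|x|,|y|\le\sqrt{2U}}\Big(1+\frac{U_1}{|xy|}\Big)\Big(1+\frac{H_1}{|y|U_1}\Big)\le H^{o(1)}\frac{H_2}{\sqrt U}\,(U+H_1).\]
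This is at most $H^{o(1)}(H^{2/3}Q^{1/2}+HQ^{-3/10})$.
\end{proof}

\subsection{Counting with two units}

\begin{lem}\label{lem-two}
Let $\lambda,\mu\in\fa$ with $|\lambda|,|\mu|\ll\sqrt V$, and let $B\ge1$. Consider the orders $\cO=\Z[\eps,\eta]$ with $\sqrt{D(\cO)}\asymp B$, where $\eps,\eta$ are units with logarithms $\lambda+O(1)$ and $\mu+O(1)$. Assume that any three of $1,\eps,\eta,\eps\eta$ are linearly independent. The number of these orders is at most
\[X^{o(1)}\,e^{\per(\lambda,\mu)+|\lambda|+|\mu|}\,B^{-3}.\]
\end{lem}

\begin{proof}
For $x,y,z\in\cO$, set $\langle x,y,z\rangle=\det(x,y,z)/\sqrt{D(\cO)}\in\Z$. Cramer's rule gives
\[d_0+d_1\eps+d_2\eta+d_3\eps\eta=0,\]
where $d_0=\langle\eps,\eta,\eps\eta\rangle$, $d_1=-\langle1,\eta,\eps\eta\rangle$, $d_2=\langle1,\eps,\eps\eta\rangle$ and $d_3=-\langle1,\eps,\eta\rangle$. Set $f=\langle1,\eps,\eps^2\rangle$ and $k=\langle1,\eta,\eta^2\rangle$. These six integers are nonzero.

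Dividing the three entries of a determinant by a unit does not change it, and $\per(\lambda,-\mu)+\per(-\lambda,\mu)\le|\lambda|+|\mu|$. So \eqref{eq-per} gives
\begin{equation}\label{eq-sizes}
d_3\ll\frac{e^{\per(\lambda,\mu)}}{B},\qquad f\ll\frac{e^{|\lambda|}}{B},\qquad k\ll\frac{e^{|\mu|}}{B},\qquad d_1d_2\ll\frac{e^{|\lambda|+|\mu|}}{B^2}.
\end{equation}

We have $\eta=-(d_0+d_1\eps)/(d_2+d_3\eps)$. Set $J=d_0d_3-d_1d_2$. Multiplying the entries of $\langle1,\eps,\eta\rangle$ by $d_2+d_3\eps$ and expanding in $1,\eps,\eps^2$ gives $\Nm(d_2+d_3\eps)=fJ$. Comparing the Vandermonde determinants of $\eps$ and $\eta$ gives $k=fJ^3/\Nm(d_2+d_3\eps)^2$. Therefore, using also the symmetry between $\eps$ and $\eta$,
\begin{equation}\label{eq-norms}
J=fk,\qquad \Nm(d_2+d_3\eps)=-\Nm(d_0+d_1\eps)=f^2k,\qquad \Nm(d_1+d_3\eta)=\pm k^2f .
\end{equation}
Since $\Nm(x+y\eps)=x^3+b_1x^2y+b_2xy^2+y^3$, we deduce that
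\begin{equation}\label{eq-div}
d_2\mid f^2k-d_3^3,\qquad d_1\mid k^2f\mp d_3^3 .
\end{equation}

The integers $d_1,d_2,d_3,f,k$ determine $\cO$ up to $O(1)$ choices. Indeed, $J=fk$ gives $d_0$. The two equations for $\eps$ in \eqref{eq-norms} are then a linear system for $(b_1,b_2)$, with determinant $\pm d_0d_1d_2d_3J\ne0$. Finally $\eps$ determines $\eta$.

If neither $|f^2k|$ nor $|k^2f|$ equals $|d_3|^3$, we choose $d_3,f,k$, and \eqref{eq-div} leaves $X^{o(1)}$ values of $d_1,d_2$. Otherwise we choose $d_1,d_2,d_3$, and there are $X^{o(1)}$ values of $f,k$. In both cases \eqref{eq-sizes} gives the stated bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop-main}}

The units of an order generate a suborder with the same units. By \eqref{eq-over} and \eqref{eq-cusick}, it suffices to treat orders that are generated by their units. Such an order is $\Z[\eps,\eta]$, where $\lambda=\log|\eps|$ and $\mu=\log|\eta|$ are as in Lemma \ref{lem-geom}.

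We have $1\ll|\lambda|\le|\mu|\ll V$ and $D\ll X^4$. So we can sort the orders into $V^{O(1)}$ cells, in each of which $\lambda$, $\mu$ and $\log D$ vary by $O(1)$. Fix a cell. For one of its members, write
\[|\lambda|=s\sqrt V,\qquad |\mu|=s'\sqrt V,\qquad \per(\lambda,\mu)=r\sqrt V,\qquad \sqrt D=X^\Delta .\]
Lemma \ref{lem-geom} and \eqref{eq-cusick} give
\begin{equation}\label{eq-constraints}
s\le s',\qquad ss'\le\frac4{1+3\psi^2},\qquad r\le\frac{1+3\psi}2\,s',\qquad \Delta\le s+o(1).
\end{equation}
Say that a set of orders has \emph{exponent at most} $E$ if the sum of $\sqrt D$ over it is at most $X^{E+o(1)}$. We show that the non-special orders of the cell have exponent at most $3-c$.

A given $\eps$ occurs for $O(1)$ orders of the cell. The trivial bound therefore gives the exponent $s+\Delta\le2s+o(1)$. So we may assume that $1.49\le s\le2$.

\paragraph{Independent units}
Consider the orders for which any three of $1,\eps,\eta,\eps\eta$ are independent. Set $\Sigma=r+s+s'$. Lemma \ref{lem-two}, and Lemma \ref{lem-one} with $Q=X^{s-\Delta}$, bound their exponent by
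\[\min\Big\{\Sigma-2\Delta,\ \max\Big(\frac{4s+6\Delta}5,\ \frac{7s}6+\frac\Delta2\Big)\Big\}.\]
We eliminate $\Delta$ by averaging, with weights $(3/8,5/8)$ for the first term of the maximum and $(1/5,4/5)$ for the second. The exponent is at most
\begin{equation}\label{eq-exponent}
\max\Big\{\frac38\Big(\Sigma+\frac{4s}3\Big),\ \frac15\Big(\Sigma+\frac{14s}3\Big)\Big\}.
\end{equation}
By \eqref{eq-constraints},
\[\Sigma+\frac{4s}3\le\frac{7s}3+\frac{6(1+\psi)}{(1+3\psi^2)\,s},\qquad 1.49\le s\le\frac2{\sqrt{1+3\psi^2}} .\]
The right side is convex in $s$, so it suffices to examine the endpoints. We have $6(1+\psi)\le6.5\,(1+3\psi^2)$ for all real $\psi$, so the value at $s=1.49$ is less than $7.85$. At the other endpoint, the Cauchy--Schwarz inequality bounds the value by
\[\frac{2(23/6+3\psi/2)}{\sqrt{1+3\psi^2}}\le2\sqrt{(23/6)^2+3/4}<7.87 .\]
Hence $\Sigma+4s/3<7.87$ and $\Sigma+14s/3<14.54$. So \eqref{eq-exponent} is less than $2.96$.

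\paragraph{Aligned units}
For the remaining orders, three of $1,\eps,\eta,\eps\eta$ are aligned. After dividing by a unit and possibly inverting $\eps$ or $\eta$, we have
\[a_1\eps+a_2\eta+a_3=0\]
with $a$ admissible. The order $\Z[\eps,\eta]$ is the ring attached to one of the forms $\Phi_t$.

Suppose first that $a_1+a_2\ne0$. By \eqref{eq-index} and \eqref{eq-per},
\begin{equation}\label{eq-asize}
|a_2|\ll X^{(s-\Delta)/3},\qquad |a_1|\ll X^{(s'-\Delta)/3}.
\end{equation}
By \eqref{eq-hesse}, $a_3$ divides the nonzero integer $a_1^3+a_2^3$. Now fix $a$. The restriction of $\ell_1\ell_2\ell_3$ to the points $xe_1+ye_3$ is $\pm a_2^2xy(a_3x-a_1y)$. So each of the coefficients $b_1,b_2$ of $\eps$ determines $t$, and there are $O(X^{s/2})$ values of $t$. The exponent is at most
\[\frac{s+s'-2\Delta}3+\frac s2+\Delta\le\frac{5s}6+\frac4{3s}+\frac\Delta3\le\frac73+\frac\Delta3 .\]
If $\Delta\le2-\kappa/5$, this is at most $3-\kappa/15$. Otherwise \eqref{eq-constraints} gives $s-\Delta\le\kappa/5$ and $s'-\Delta\le3\kappa/5$. By \eqref{eq-asize}, $a_2\ll X^{\kappa/15}$, $a_1\ll X^{\kappa/5}$ and $a_3\ll X^{3\kappa/5}$. Hence $\Pi\le X^\kappa$, and the orders are special by Lemma \ref{lem-special}(iii).

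\paragraph{The family of Cassels}
Suppose finally that $a_1=-a_2=\pm1$, so that $\eps-\eta$ is a nonzero integer. Then $P+1$ has two distinct integer roots, and
\[P(x)=(x-r_1)(x-r_2)(x-r_3)-1,\qquad r_i\in\Z .\]
The $r_i$ are distinct, since otherwise $\eps^2\eta=1$ or $\eps\eta^2=1$. The units $\eps-r_i$ have product one and include $\eps$ and $\eta$. So any two of them generate all the units.

Number the $r_i$ so that $|r_1-r_2|$ is the smallest gap. Restrict to dyadic ranges $|r_1-r_2|\asymp X^y$ and $|r_1-r_3|\asymp|r_2-r_3|\asymp X^x$, with $0\le y\le x$. The order $\Z[\eps]$ depends only on the differences of the $r_i$, so there are $O(X^{x+y})$ orders. Bounded gaps contribute $O(1)$, so we may assume that $X^x$ is large.

The distance from $r_i$ to the nearest root of $P$ is then comparable to the inverse of the product of the two gaps at $r_i$. So $\sqrt D\asymp X^{2x+y}$. Up to $O(1)$ and a permutation of the coordinates, the logarithms of $\eps-r_1$ and $\eps-r_2$ are
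\[(-x-y,\ y,\ x)\sqrt V\qquad\text{and}\qquad(y,\ -x-y,\ x)\sqrt V .\]
The condition $R\le V$ gives $x^2+2xy\le1+o(1)$. The exponent is at most $E=3x+2y$, and
\[E^2\le9(x^2+2xy)-2xy\le9-2xy+o(1).\]
Suppose that $E\ge3-c$, with $c$ small compared with $\kappa$. Then $x\ge1/2$ and $xy\le3c+o(1)$, so $y\le7c$ and $2x+y\ge2-3c$. The triple $(1,\eps-r_1,\eps-r_2)$ is aligned with $\Pi=|r_1-r_2|\le X^\kappa$. By Lemma \ref{lem-special}(iii), these orders are special. This completes the proof of Proposition \ref{prop-main}.\qed

\section{Counting of flat tori}

For an admissible $a$ and $T\in\mathcal T_a$ as in Lemma \ref{lem-family}, set
\[W(a,T):=\sum_{\cO\supset\cO_{a,T}}\frac{\nu(\cO)L(1,\cO)}{[\cO:\cO_{a,T}]} .\]
The following mean value estimate is proved in the Appendix.

\begin{prop}\label{prop-mean}
There exist $c_0>0$, and numbers $0\le w(a)\ll1$ with $w(1,1,1)>0$, such that the following holds. Let $a$ be admissible with $\Pi\le X^{1/100}$. Let $J$ be a set of $O(X)$ consecutive elements of $\mathcal T_a$ with $X^{1/2}\le|T|\le X^2$. Then
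\[\sum_{T\in J}W(a,T)=w(a)|J|+O(X^{1-c_0}).\]
\end{prop}

\begin{theorem}\label{thm-precise}
For every sufficiently small $\kappa>0$ there exists $c>0$ such that
\[\sum_{R(\cO)\le V}\nu(\cO)h(\cO)=\sum_{\Pi(a)\le X^\kappa}\frac{w(a)}{2\,\Pi(a)^2}\int_{\sqrt V/2}^{\sqrt{V+\delta(a)}}\frac{e^{3u}\,du}{u^2-\delta(a)}+O(X^{3-c}),\]
where $a$ runs over the admissible triples up to sign.
\end{theorem}

\begin{proof}
By \eqref{eq-cnf} and Proposition \ref{prop-main}, we may restrict the sum to special orders. By Lemma \ref{lem-special}(i), each of them comes from exactly one pair $(a,T)\in\cS(V)$.

By \eqref{eq-RD} and \eqref{eq-range}, a given $a$ occurs with $O(X\Pi^{\kappa-1})$ values of $T$, and
\begin{equation}\label{eq-Dmax}
\sqrt{D(\cO_{a,T})}\ll X^2\Pi^{2\kappa-1}.
\end{equation}
Since $\sum_a\Pi^{3\kappa-2}$ converges, the sum of $\sqrt{D(\cO_{a,T})}$ over $\cS(V)$ is $O(X^3)$. By Lemma \ref{lem-over}(ii), the overorders of index $f>X^\kappa$ contribute to $W(a,T)$ at most
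\[X^{o(1)}\sum_{f>X^\kappa,\ f^2\mid D(\cO_{a,T})}f^{-2/3}\ll X^{-\kappa/2}.\]
All the other overorders are special with regulator $R_{a,T}$, by Lemma \ref{lem-special}(ii). So \eqref{eq-cnf} gives
\[\sum_{R(\cO)\le V}\nu(\cO)h(\cO)=\sum_{(a,T)\in\cS(V)}\frac{\sqrt{D(\cO_{a,T})}}{4R_{a,T}}\,W(a,T)+O(X^{3-c}).\]

On $\cS(V)$ the error terms in \eqref{eq-RD} are $O(X^{-1/2})$. We may therefore drop them, both in the summand and in the condition $R_{a,T}\le V$. With $u=\tau-\alpha$, the weight of $W(a,T)$ becomes $T^2/(4\Pi^3(u^2-\delta(a)))$, which increases with $|T|$.

For each sign of $T$, we apply partial summation and Proposition \ref{prop-mean}. By \eqref{eq-Dmax}, replacing $W(a,T)$ by $w(a)$ and the sum by an integral costs $O(X^{3-c_0}\Pi^{2\kappa-1})$. Summed over $a$, this is at most $X^{3-c_0+2\kappa^2+o(1)}$, which is acceptable for small $\kappa$. The class $\mathcal T_a$ has density $\Pi^{-2}$, so the main term for $a$ is
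\[\frac{2w(a)}{\Pi^2}\int\frac{T^2\,dT}{4\Pi^3(u^2-\delta(a))}=\frac{w(a)}{2\Pi^2}\int\frac{e^{3u}\,du}{u^2-\delta(a)},\]
where $u$ runs from $(1-\kappa)\sqrt V-\alpha$ to $\sqrt{V+\delta(a)}$. Moving the lower limit to $\sqrt V/2$ changes the total by $O(X^{3-3\kappa})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-tori} and \ref{thm-class}]
For $\Pi\le X^\kappa$ we have $0\le\delta(a)\le\alpha^2\le\kappa\alpha\sqrt V$. So the integral in Theorem \ref{thm-precise} equals
\[\frac{e^{3\sqrt{V+\delta(a)}}}{3V}\big(1+O(V^{-1/2})\big)=\frac{e^{3\sqrt V}}{3V}\big(1+O(\Pi^{2\kappa}V^{-1/2})\big).\]
The series $\sum_a\Pi^{2\kappa-2}$ converges, and its tail beyond $X^\kappa$ is $O(X^{-\kappa/2})$. Hence
\[\sum_{R(\cO)\le V}\nu(\cO)h(\cO)=\frac{e^{3\sqrt V}}{V}\Big(\frac16\sum_a\frac{w(a)}{\Pi(a)^2}+O(V^{-1/2})\Big).\]
The constant is positive because $w(1,1,1)>0$. With the weight of Lemma \ref{lem-tori}, this is Theorem \ref{thm-tori} with the constant \eqref{eq-constant}. With $\nu=1$, dividing by $6$ gives Theorem \ref{thm-class}.
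\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-shape}]
By Lemma \ref{lem-special}(i), we can choose $\kappa$ so small that the tori associated with special orders have their shape in $\mathcal U$. The other tori are bounded by Lemma \ref{lem-tori}, \eqref{eq-cnf} and Proposition \ref{prop-main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-equi}]
By the main theorem of \cite{ELMV11}, the tori of $\SL_3(\Z)$ are partitioned into finite packets. The tori in a packet have the same volume and discriminant, and the average of the $\mathcal P_F$ over a packet tends to $m_\Gamma$ as the discriminant tends to infinity. The tori of volume at most $V$ form a union of packets, and only finitely many packets have bounded discriminant. So the average of the $\mathcal P_F$ over these tori tends to $m_\Gamma$. We conclude with Theorem \ref{thm-tori}.
\end{proof}

\section{Appendix: Class numbers in a family}

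We prove Proposition \ref{prop-mean}. We approximate $L(1,\cO)$ by a short sum outside a small set of fields, using a zero density estimate. This device was used for families of number fields by Duke \cite{Duk}.

\begin{theorem}[Kowalski--Michel {\cite[Theorem 2]{KM}}]\label{thm-KM}
Consider a set of $O(Q)$ cuspidal automorphic representations of $\mathrm{GL}_n$ over $\Q$, of conductor at most $Q$. Assume that they have the same archimedean component and satisfy the Ramanujan bound at all finite places. For $\sigma\ge3/4$ and $H\ge2$, their $L$-functions have together $O(H^BQ^{B(1-\sigma)})$ zeros with $\mathrm{Re}\,s\ge\sigma$ and $|\mathrm{Im}\,s|\le H$. The constant $B$ depends only on $n$.
\end{theorem}

Let $K$ be a totally real cubic field. Then $L(s,\cO_K)=\zeta_K(s)/\zeta(s)$ is either a product of two even Dirichlet $L$-functions, or the $L$-function of an even dihedral Maass form of eigenvalue $1/4$ and level $D_K$. It determines $K$, and there are $O(Q)$ such fields with $D_K\le Q$. So there is an absolute $\sigma_0\in(0,1/8)$ with the following property. Apart from $X^{1/2+o(1)}$ \emph{exceptional} fields, if $D_K\le X^9$ then $L(s,\cO_K)$ has no zero with
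\[\mathrm{Re}\,s\ge1-2\sigma_0,\qquad |\mathrm{Im}\,s|\le2\log^2X .\]

\begin{proof}[Proof of Proposition \ref{prop-mean}]
Index the family by $t$, and write $\cO_t$ for the ring attached to $\Phi_t$. It is $\Z[x]/(P_t)$, where $P_t$ is monic with coefficients affine in $t$. The set $J$ corresponds to an interval of integers $t$, on which $D(\cO_t)\ll X^8$. Set $y=X^{1/20}$.

\medskip
\textbf{Step 1: truncation.} By Lemma \ref{lem-over}(ii), the overorders of index greater than $y$ contribute $X^{o(1)}y^{-2/3}$ to $W(a,T)$.

For fixed $a$, the unit $u_1/u_2$ determines $T$, and its logarithm is $O(\sqrt V)$. So each field occurs for $O(V)$ values of $t$. The exceptional fields therefore contribute $X^{1/2+o(1)}$ to the sum, and also to the truncated sum below.

For the other fields, the Borel--Carath\'eodory and three circles theorems give $|L(s,\cO_K)|\le X^{o(1)}$ for $\mathrm{Re}\,s\ge1-\sigma_0$ and $|\mathrm{Im}\,s|\le\log^2X$. The same bound holds for $L(s,\cO)$, which differs from $L(s,\cO_K)$ only at the primes dividing $D(\cO)$. Shifting the contour to $\mathrm{Re}\,z=-\sigma_0$, we obtain
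\[\sum_{n\ge1}\frac{\chi_\cO(n)}{n}e^{-n/y}=\frac1{2\pi i}\int_{(1)}L(1+z,\cO)\Gamma(z)y^z\,dz=L(1,\cO)+O(X^{o(1)}y^{-\sigma_0}).\]
Up to $O(X^{1-c_0})$, the sum in the proposition is thus
\begin{equation}\label{eq-trunc}
\sum_{f\le y}\sum_{n\ge1}\frac{e^{-n/y}}{fn}\sum_{t}c_t(f,n),\qquad c_t(f,n):=\sum_{[\cO:\cO_t]=f}\nu(\cO)\chi_\cO(n).
\end{equation}

\medskip
\textbf{Step 2: periodicity.} Consider a lattice containing $\cO_t$ with index $f$. Its structure constants are polynomials in $t$ with coefficients in $f^{-2}\Z$. So the class of $t$ modulo $f^2q$ determines whether it is a ring, and determines its reduction modulo $q$. If $p\notin S$ and $p\nmid f$, then $\nu_p(\cO)=1$ because $\cO_t$ is monogenic. Hence $c_t(f,n)$ is periodic in $t$, with period $O(f^4n)$, and it is bounded by $f^{1/3}(fn)^{o(1)}$. Let $\bar c(f,n)$ be its mean value. Then \eqref{eq-trunc} equals
\begin{equation}\label{eq-means}
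|J|\sum_{f\le y}\sum_{n\ge1}\frac{\bar c(f,n)}{fn}\,e^{-n/y}+O(y^6).
\end{equation}

\medskip
\textbf{Step 3: local densities.} By the Chinese remainder theorem,
\[\bar c(f,n)=\prod_p\bar c_p(v_p(f),v_p(n)).\]
Here $\bar c_p(k,j)$ is the mean over $t\in\Z_p$ of the sum of $\nu_p(\cO)\chi_\cO(p^j)$ over the rings $\cO$ containing $\cO_t\otimes\Z_p$ with index $p^k$. Lemma \ref{lem-over}(ii) gives
\[|\bar c_p(k,j)|\le9(k+1)(j+1)p^{\lfloor k/3\rfloor}.\]

Let $p\notin S$ with $p>3$. Then $\bar c_p(0,0)=1$. We claim that $\bar c_p(0,1)$ and $\bar c_p(1,0)$ are $O(1/p)$, uniformly in $a$.

The number $1+\chi_{\cO_t}(p)$ counts the zeros of $\Phi_t$ in $\mathbb P^1(\mathbb F_p)$. By \eqref{eq-thue}, the points $e_i$ are never zeros. Every other point is a zero for exactly one $t$ modulo $p$. This gives the first claim.

If there is an overorder of index $p$, then $\Phi_t$ has a multiple zero modulo $p$. So $t$ is a critical value of the map $-\Phi_0/(\ell_1\ell_2\ell_3)$. This map has degree three modulo $p$ by \eqref{eq-thue}, and it is separable because $p>3$. It has at most four critical values, which gives the second claim.

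It follows that
\[\sum_{k,j\ge0}|\bar c_p(k,j)|\,p^{-0.9(k+j)}=1+O(p^{-1.7}),\qquad\text{hence}\qquad\sum_{f,n}\frac{|\bar c(f,n)|}{(fn)^{0.9}}\ll1,\]
uniformly in $a$. Set
\[w(a):=\sum_{f,n}\frac{\bar c(f,n)}{fn}=\prod_pw_p(a),\qquad w_p(a):=\sum_{k,j\ge0}\frac{\bar c_p(k,j)}{p^{k+j}} .\]
Then $w(a)\ll1$. Since $1-e^{-n/y}\le(n/y)^{1/10}$, the double sum in \eqref{eq-means} is $w(a)+O(y^{-1/10})$. This proves the asymptotic formula.

\medskip
\textbf{Step 4: positivity.} The factor $w_p(a)$ is the mean over $t\in\Z_p$ of a sum of nonnegative terms, one for each ring containing $\cO_t\otimes\Z_p$. It is positive as soon as $\nu_p(\cO_t)>0$ on a residue class of $t$. This always holds for $p\notin S$.

Let $p\in S$ and $a=(1,1,1)$. The three points $e_i$ are distinct modulo $p$, so only $p-2$ points of $\mathbb P^1(\mathbb F_p)$ can be zeros of some $\Phi_t$. Each is a zero for a single $t$ modulo $p$. Hence some $\Phi_t$ is irreducible modulo $p$, and then $\nu_p(\cO_t)=3$. The Euler product converges absolutely, so $w(1,1,1)>0$.
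\end{proof}

\end{document}
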